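# State evolution for all time, and from a random start, in rank-one matrix estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fletcher and Rangan proved that state evolution describes any fixed number of iterations of their approximate message passing (AMP) algorithm for a rank-one matrix in Gaussian noise. We prove that, when state evolution tends to a stable limit, it describes all iterations simultaneously, and the iterates converge geometrically at fixed dimension. We then determine the entire trajectory of the MMSE version from a random start, for a broad class of centred priors. It follows state evolution started at $\zeta^2/N$, where $\zeta$ is Gaussian with an explicit variance. Both the rectangular and the symmetric model are covered.

## 1. Introduction

The main theorem of Fletcher and Rangan [1], which builds on [2, 3], identifies the empirical law of the $t$-th iterate of their algorithm IterFac as the dimension $N\to\infty$ with $t$ fixed. For centred priors and a random start, it gives zero correlation $\rho(t,N)$ with the signal at every fixed $t$. Section 5.3 of [1] leaves open whether $\lim_N\lim_t\rho(t,N)>0$.

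### Previous results

* **Long horizons.** General AMP iterations are controlled for $o(\log N/\log\log N)$ steps by Rush and Venkataramanan [5], and for $o(\log N)$ steps by Reeves [6]. Li and Wei [7] developed a non-asymptotic framework that reaches $N/\mathrm{polylog}\,N$ steps for $\mathbb Z_2$ synchronization, the symmetric model with a uniform $\pm1$ signal. They also apply it to sparse PCA.
* **Convergence at fixed dimension.** For $\mathbb Z_2$ synchronization, Celentano, Fan and Mei [11] proved that AMP from a spectral start converges for sufficiently large signal strength $\lambda$. For all $\lambda>1$ they proved local stability, with no bound on the size of the basin.
* **Centred priors.** Montanari and Venkataramanan [4] analysed a spectral start for fixed $t$. Li, Fan and Wei [8] analysed a random start for $\mathbb Z_2$ synchronization, in a theorem stated for $\lambda\le1.2$. They proved escape in $O(\log N)$ steps and tracked $N/\log^2N$ steps. Chen, Shen and Xu [9] treated phase retrieval up to $N^{1/3}/\mathrm{polylog}\,N$ steps. The recent paper [10] notes that convergence from a random start is known only in special cases.

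### What is new

1. Theorem 1 removes the horizon entirely, for general smooth adaptive denoisers, under two explicit stability conditions. It also gives geometric convergence of the iterates.
2. Theorem 2 treats a random start for a broad class of centred priors, symmetric or not, at almost every signal strength above the spectral threshold. It gives the whole trajectory, the escape time up to $O_P(1)$, and the law of the random delay. It answers the question of [1] for MMSE IterFac with a data-driven signal-to-noise parameter.
3. Corollary 3 proves convergence of spectrally initialized AMP for $\mathbb Z_2$ synchronization for every $\lambda>1$.

We assume more smoothness than [1]. Unlike [7, 8], we keep $\lambda$ fixed and give no error rate in $N$.

Several ingredients are borrowed. Lemma 4 is a form of Bolthausen's conditioning [3], close to the decompositions in [6, 7]. Conditioning on an AMP run in order to study its neighbourhood appears in [12]. The amplitude estimator and the noisy linear recursion in Section 6 follow [8]. The main new step is the nonlinear contraction in Proposition 7.

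## 2. Results

For $a,b\in\mathbb R^N$ put $\langle a,b\rangle=a^{\mathsf T}b/N$, $\|a\|^2=\langle a,a\rangle$ and $\langle a\rangle=\sum_i a_i/N$. On other spaces $|\cdot|$ is the Euclidean norm. A vector is $o(1)$ if its norm tends to zero. Functions act entrywise. We write $\mathrm{emp}$ for the empirical law of the rows and $W_2$ for the quadratic Wasserstein distance.

### 2.1 State evolution for all time

Let
$$A=\frac\lambda N\theta\theta^{\mathsf T}+W,$$
where $W$ is GOE, with variance $1/N$ off the diagonal and $2/N$ on it. The entry $\theta_i$ is the first coordinate of a label $y_i$, which lies in a fixed closed subset of a Euclidean space. Assume $\mathrm{emp}(y)\to\mathrm{Law}(Y)$ in $W_2$, and let $\Theta$ be the first coordinate of $Y$.

Starting from $m_{-1}=0$, $m_0$ and $\nu_0$, iterate for $t\ge1$:
$$
\begin{gathered}
x_t=Am_{t-1}-b_{t-1}m_{t-2},\qquad \mu_t=\big(\nu_{t-1},\langle g_t(x_t,y)\rangle\big),\\
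m_t=f_t(x_t,y;\mu_t),\qquad b_t=\langle f_t'(x_t,y;\mu_t)\rangle,\qquad \nu_t=\langle h_t(x_t,y;\mu_t)\rangle .
\end{gathered}\tag{1}
$$
A prime denotes $\partial_x$. The functions $g_t,h_t$ are vector-valued, and the first two components of $h_t$ are $\lambda\theta f_t$ and $f_t^2$. Thus $\nu_t$ begins with
$$\alpha_t=\lambda\langle\theta,m_t\rangle,\qquad q_t=\|m_t\|^2,$$
and we require this of $\nu_0$ too. The *rule* $(f_t,g_t,h_t)$ has period $d\in\{1,2\}$ in $t$.

**The rectangular model.** Split the indices into blocks $I_0,I_1$ carrying the right and left factors, and record the block in the label. Block indices are read modulo 2. Let $f_t$ vanish off $I_t$, and let the statistics use only $I_t$. Then only the off-diagonal block of $A$ is used, and (1) is IterFac up to rescaling. One IterFac iteration is two steps of (1).

A rule is *regular* near a parameter value if the following holds on a neighbourhood of it. The functions $f,f',g,h$ are $C^1$ in $(x,\mu)$. They and their first derivatives in $(x,\mu)$ are continuous in $(x,y,\mu)$. With $\Xi=1+|x|+|y|$,
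$$
|f'|+|f''|\le C,\qquad |f|+|\partial_\mu f|+|\partial_\mu f'|+|g'|+|h'|\le C\Xi,\qquad |g|+|h|+|\partial_\mu h|\le C\Xi^2 .
$$

For $\nu=(\alpha,q,\dots)$ and an independent standard Gaussian $G$, define
$$
X^\nu=\alpha\Theta+\sqrt q\,G,\qquad \mu_t^\nu=\big(\nu,\mathbb Eg_t(X^\nu,Y)\big),\qquad \Psi_t(\nu)=\mathbb Eh_t(X^\nu,Y;\mu_t^\nu).
$$
Consider a $d$-periodic sequence with $\nu_t^*=\Psi_t(\nu_{t-1}^*)$ and $q_t^*>0$. Write $X_t^*,\mu_t^*$ for $X^\nu,\mu_t^\nu$ at $\nu=\nu^*_{t-1}$. We call $\nu^*$ a *stable cycle* if the rule at time $t$ is regular near $\mu_t^*$ and:

* **(S1)** the matrix $D\Psi_2(\nu_1^*)\,D\Psi_1(\nu_0^*)$ has spectral radius less than 1;
* **(S2)** $\chi_1\chi_2<1$, where $\chi_t=\mathbb Ef_t'(X_t^*,Y;\mu_t^*)^2$.

Condition (S2) is the de Almeida–Thouless condition.

**Theorem 1.** *Let $y,m_0,\nu_0$ be deterministic, with $\nu_0\to\bar\nu_0$. Put $\bar\nu_t=\Psi_t(\bar\nu_{t-1})$, and write $X_t,\bar\mu_t$ for $X^\nu,\mu^\nu_t$ at $\nu=\bar\nu_{t-1}$. Suppose the rule at time $t$ is regular near $\bar\mu_t$, and $\bar\nu_t-\nu_t^*\to0$ for a stable cycle. Then there is $\kappa<1$ such that, almost surely:*

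*(a)*
$$\lim_{N\to\infty}\ \sup_{t\ge1}\ W_2\Big(\mathrm{emp}(y,x_t,m_t),\ \mathrm{Law}\big(Y,X_t,f_t(X_t,Y;\bar\mu_t)\big)\Big)=0 .$$

*(b) For all large $N$ there are vectors $m_t^\infty$, $d$-periodic in $t$, with $\|m_t-m_t^\infty\|\le C\kappa^t$ for all $t$. The constant $C$ may be random but does not depend on $N$ or $t$.*

The conclusion of the main theorem of [1] is (a) without the supremum.

### 2.2 The random start

We treat two cases together:

* *Rectangular:* $d=2$, and $I_0,I_1$ partition the indices with $|I_j|=p_jN+O(1)$ and $p_j>0$.
* *Symmetric:* $d=1$, $I_0=I_1$ is the whole index set, and $p_0=p_1=1$.

Write $1_t$ for the indicator of $I_t$. The $\theta_i$ are independent, with law $\pi_j$ on $I_j$. Each $\pi_j$ has mean 0 and variance 1, and $U_j$ denotes a sample from it.

We assume that the tilted probability measures proportional to $e^{vu-Bu^2/2}\pi_j(du)$ exist, and that their fourth central moments are bounded over $(v,B)\in\mathbb R\times[0,B_0]$ for every $B_0$. This holds for all bounded priors. It also holds for finite Gaussian mixtures with atoms allowed, such as Bernoulli–Gaussian priors.

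Let $F_j(v,B)$ be the mean of the tilted measure, and put
$$
\eta_j(x;a)=\frac{F_j(ax,a^2)}a=\frac{\mathbb E[U_j\mid aU_j+G=x]}{a},\qquad \eta_j(x;0)=x,
$$
$$
\Sigma_j(x;r)=\mathbb E\big[e^{-(x-rU_j)^2/2}-e^{-(x+rU_j)^2/2}\big].
$$

**Algorithm.** Let $m_0$ be standard Gaussian on $I_0$, zero elsewhere, and independent of $(\theta,W)$. With $x_t$ as in (1) and $\mathrm{sgn}(0)=1$, set
$$
\begin{gathered}
\tilde x_t=\frac{x_t}{\|m_{t-1}\|},\qquad \hat r_t=\Big(\frac{\|1_t\tilde x_t\|^2}{p_t}-1\Big)_+^{1/2},\qquad \hat a_t=\hat r_t\,\mathrm{sgn}\langle1_t\Sigma_t(\tilde x_t;\hat r_t)\rangle,\\
m_t=1_t\,\eta_t(\tilde x_t;\hat a_t),\qquad b_t=\frac{\langle1_t\eta_t'(\tilde x_t;\hat a_t)\rangle}{\|m_{t-1}\|}.
\end{gathered}\tag{2}
$$
Up to scaling, this is MMSE IterFac with the signal amplitude estimated from the current iterate. The precomputed amplitude in [1] is identically zero for centred priors. The sign of $\hat a_t$ matters only for asymmetric priors.

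Define
$$R_j(s)=1-\mathrm{mmse}(U_j\mid\sqrt s\,U_j+G),\qquad H_j=\lambda^2p_jR_j,\qquad H=H_0\circ H_1,\qquad \Lambda=\lambda^4p_0p_1 .$$
Then $H'(0)=\Lambda$. In the notation of [1], $\Lambda=\beta\tau_u^2\tau_v^2/\tau_w^2$, so $\Lambda=1$ is the spectral threshold.

For $\Lambda>1$, let $s^*$ be the smallest positive fixed point of $H$. Put $s_t^*=s^*$ for odd $t$ and $s_t^*=H_1(s^*)$ for even $t$. The squared correlation is
$$\rho(t,N)=\frac{\langle\theta,m_t\rangle^2}{\|1_t\theta\|^2\|m_t\|^2}.$$

**Theorem 2.** *Suppose $\Lambda>1$ and $H'(s^*)\ne1$. The second condition excludes only a Lebesgue-null set of $\lambda$. On an enlarged probability space there are centred Gaussian variables $\zeta=\zeta_N$ with*
$$\operatorname{Var}\zeta\to\Big(\lambda^2+\frac1{p_1}\Big)\frac{\Lambda}{\Lambda-1}$$
*such that the following holds for $s_1=\zeta^2/N$ and $s_{t+1}=H_t(s_t)$.*

*(a) In probability, $\sup_{t\ge1}|\rho(t,N)-R_t(s_t)|\to0$ and*
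$$\sup_{t\ge1}W_2\Big(\mathrm{emp}_{I_t}(\theta,\tilde x_t),\ \mathrm{Law}\big(U_t,\ \mathrm{sgn}(\zeta)\sqrt{s_t}\,U_t+G\big)\Big)\to0 .$$

*(b) With probability tending to one, $m_t$ converges geometrically along each residue class modulo $d$. For $j=0,1$, in probability,*
$$\lim_{N\to\infty}\lim_{t\to\infty}\rho(2t+j,N)=R_j(s_j^*)>0 .$$

*(c) For $0<\rho<R_1(s^*)$, the first odd $t$ with $\rho(t,N)\ge\rho$ is $2\log N/\log\Lambda+O_P(1)$.*

### 2.3 $\mathbb Z_2$ synchronization

**Corollary 3.** *Let $\theta$ be uniform on $\{\pm1\}^N$ and let $\lambda>1$. Let $v$ be the top eigenvector of $A$, with $\|v\|=1$. Put $m_0=\sqrt{1-\lambda^{-2}}\,v$, $x_1=\lambda m_0$, and*
$$m_t=\tanh(\lambda x_t),\qquad x_{t+1}=Am_t-\lambda(1-\|m_t\|^2)m_{t-1}\qquad(t\ge1).$$
*Almost surely, for all large $N$, $m_t$ converges geometrically to a solution $m^\infty$ of the TAP equation*
$$m=\tanh\big(\lambda Am-\lambda^2(1-\|m\|^2)m\big).$$
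*Both $\|m^\infty\|^2$ and $|\langle\theta,m^\infty\rangle|$ tend to the positive solution $q^*$ of $q=\mathbb E\tanh^2(\lambda^2q+\lambda\sqrt q\,G)$.*

This $q^*$ is unique and is the Bayes-optimal overlap [16]. The iteration and the initial field $h^0=\lambda x_1$ are those of [11]. The initial memory vector is printed there as $\lambda h^0$. We use $h^0/\lambda^2$, for which state evolution holds from the first step.

## 3. A Gaussian representation

Let $K=\lceil\log^2N\rceil$. Consider an algorithm that multiplies $A$ by $K$ vectors in turn. Each vector is determined by the earlier products and by initial data independent of $W$, which include $y$.

Let $z_0,\dots,z_{K-1}$ be the Gram–Schmidt orthonormalization of these vectors for $\langle\cdot,\cdot\rangle$. In case of linear dependence, choose a new direction measurably. Let $Z$ have columns $z_j$. For an $N\times K$ matrix write $Z^*=Z^{\mathsf T}/N$, which is the adjoint for our norms. Put $P=I-ZZ^*$.

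**Lemma 4.** *On an enlarged probability space,*
$$W=\Phi Z^*+Z\Phi^*+ZSZ^*+P\widetilde WP,\tag{3}$$
*with the following properties.*

* *$\Phi$ has i.i.d. standard Gaussian entries, independent of the initial data. Its columns satisfy $Wz_j-\phi_j\in\mathrm{span}(z_0,\dots,z_j)$.*
* *$\widetilde W$ is GOE and independent of the $\sigma$-field $\mathcal F$ generated by the initial data, $Z$, $WZ$ and $\Phi$.*
* *Almost surely, $\|S\|_{\rm op}\le KN^{-1/2}\log N$ for large $N$.*

*Proof.* Let $P_j$ project onto the orthogonal complement of $z_0,\dots,z_j$, and let $W'$ be an independent GOE matrix. Condition on everything before the $j$-th product. By induction and orthogonal invariance, $\langle z_j,Wz_j\rangle$, $P_jWz_j$ and $P_jWP_j$ are independent. Their laws are $\mathcal N(0,2/N)$, $\mathcal N(0,P_j)$ and that of $P_jW'P_j$.

With fresh standard Gaussian vectors $\phi_j'$, put
$$\phi_j=P_jWz_j+(I-P_j)\phi_j',\qquad \widetilde W=PWP+W'-PW'P,\qquad S=Z^*WZ-Z^*\Phi-\Phi^*Z .$$
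The first two properties follow. Identity (3) holds blockwise because $PWZ=P\Phi$.

Finally, $S_{ij}=-\langle z_i,\phi_j'\rangle$ for $i<j$, and $S_{jj}=\langle z_j,Wz_j\rangle-2\langle z_j,\phi_j'\rangle$. These are centred Gaussians of variance at most $6/N$. ∎

While $m_t$ is among the $K$ vectors, write $m_t=Z\beta_t$. Then (3) gives
$$x_{t+1}=\alpha_t\theta+\Phi\beta_t+\xi_{t+1},\qquad \xi_{t+1}=Z\big(\Phi^*m_t-b_t\beta_{t-1}+S\beta_t\big).\tag{4}$$

**Lemma 5.** *Almost surely, the following holds for all sequences $\beta,\beta'\in\mathbb R^K$ whose Gram matrix converges. The law $\mathrm{emp}(y,\Phi\beta,\Phi\beta')$ converges in $W_2$ to that of $Y$ together with an independent centred Gaussian pair having the limiting covariance.*

*Proof.* It suffices to treat orthonormal pairs. The standard singular value bound for Gaussian matrices gives $\|\Phi^*\Phi-I\|_{\rm op}\to0$.

For a fixed pair and a bounded Lipschitz test function, Hoeffding's inequality bounds the probability of a fixed deviation from the mean given $y$ by $2e^{-cN}$. The pairs have nets of size $e^{O(K)}$ at any fixed mesh. A union bound and a countable family of test functions give weak convergence uniformly over pairs. Second moments also converge, which gives $W_2$ convergence. ∎

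We use two consequences.

* **(L1)** Averages of continuous functions of at most quadratic growth converge to their Gaussian expectations. This persists under $o(1)$ perturbations of the vectors and with convergent parameters.
* **(L2)** If $|J|=o(N)$, then $\|1_J\Phi\|_{\rm op}\to0$. This follows from uniform integrability of the squared entries.

Once the almost sure events in our lemmas are fixed, all arguments are deterministic. We pass to subsequences of $N$ without comment.

## 4. The linearized noise dynamics

Let $D_t$ be real diagonal matrices depending only on the parity of $t$, and let $\mathrm{tr}$ be the normalized trace. For inputs $u_{-1},u_0,\dots$ consider
$$n_t=D_tw_t+u_t,\qquad w_{t+1}=\widetilde Wn_t-(\mathrm{tr}D_t)\,n_{t-1},\qquad w_{-1}=n_{-2}=0 .\tag{5}$$
Its solution is $w_t=\sum_{s<t}V_{t,s}u_s$, where $V_{s+1,s}=\widetilde W$, $V_{s+2,s}=\widetilde WD_{s+1}\widetilde W-\mathrm{tr}D_{s+1}$, and
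$$V_{t+1,s}=\widetilde WD_tV_{t,s}-(\mathrm{tr}D_t)D_{t-1}V_{t-1,s}.$$

**Lemma 6.** *For each $N$, take an $\mathcal F$-measurable family of $O(K)$ triples $(D_0,D_1,E)$, where $\|D_j\|_{\rm op}\le C_0$ and $E$ is a subspace of dimension $O(K)$. Almost surely the following holds.*

*Choose any sequence of these triples with $\mathrm{tr}D_j^2\to\chi_j$ and $\chi_0\chi_1<1$. Choose any index sets $J$ with $|J|=o(N)$, and let $Q$ project onto $E+\mathbb R^J$. Then for all fixed $t>s$,*
$$\limsup_N\|V_{t,s}\|_{\rm op}\le C\kappa_0^{t-s},\qquad \|QV_{t,s}Q\|_{\rm op}\to0,$$
*where $C$ and $\kappa_0<1$ depend only on $C_0,\chi_0,\chi_1$.*

*Proof.* We use the strong asymptotic freeness theorem of Fan, Sun and Wang [13, Section 4]:

> Let $\mathbf B$ be a fixed number of deterministic $N\times N$ matrices with uniformly bounded norms. Let $\mathsf s$ be a standard semicircular element free from $(M_N,\mathrm{tr})$. For any fixed self-adjoint $*$-polynomial $\mathcal P$ and $\delta>0$, almost surely for large $N$ the spectrum of $\mathcal P(\widetilde W,\mathbf B)$ lies within $\delta$ of that of $\mathcal P(\mathsf s,\mathbf B)$.

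Apply this to $\mathcal P^*\mathcal P$ for an arbitrary polynomial $\mathcal P$. Since the deterministic sequence is arbitrary, $\|\mathcal P(\widetilde W,\mathbf B)\|_{\rm op}\le\|\mathcal P(\mathsf s,\mathbf B)\|+\delta$ with probability tending to one, uniformly over bounded $\mathbf B$.

The left side is Lipschitz in $\widetilde W$, for the Frobenius norm, on $\{\|\widetilde W\|_{\rm op}\le3\}$. Gaussian concentration for a Lipschitz extension therefore gives
$$\mathbb P\Big(\|\widetilde W\|_{\rm op}\le3,\ \ \|\mathcal P(\widetilde W,\mathbf B)\|_{\rm op}>\|\mathcal P(\mathsf s,\mathbf B)\|+2\delta\Big)\le e^{-cN}.$$

Condition on $\mathcal F$, and let $\mathbf B$ consist of the $D_j$, the scalars $\mathrm{tr}D_j$, and $Q$. For small $\epsilon$ there are at most $e^{cN/2}$ sets with $|J|\le\epsilon N$. Also $\|\widetilde W\|_{\rm op}\le3$ eventually. By a union bound and Borel–Cantelli, it suffices to prove both claims with $\mathsf s$ in place of $\widetilde W$.

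Realize $\mathsf s=\ell+\ell^*$, with $\ell$ the unilateral shift, in the free product of the shift algebra with $(M_N,\mathrm{tr})$. Then
$$\ell^*B\ell=\mathrm{tr}B\qquad(B\in M_N).$$
Indeed $\ell^*\ell=1$, and a traceless $B$ maps the range of $\ell$ into words beginning with a matrix letter, which $\ell^*$ annihilates. By induction from the recursion,
$$V_{t,s}=\sum_{i=0}^{t-s}\ell_1D_{t-1}\ell_2D_{t-2}\cdots D_{s+1}\ell_{t-s},$$
where in the $i$-th term $\ell_r=\ell$ for $r\le i$ and $\ell_r=\ell^*$ for $r>i$. The subtraction in the recursion cancels exactly the terms beginning with $\ell^*D_t\ell$.

The same identity gives $\|\ell B_1\ell\cdots B_r\ell\|^2=\prod_i\mathrm{tr}(B_i^*B_i)$. So in each term every diagonal factor, with at most one exception, contributes $(\mathrm{tr}D^2)^{1/2}$ to the norm. The exception contributes at most $C_0$. Summing the $t-s+1$ terms proves the first claim, which is an inequality of Haagerup type [17].

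Each term begins with $\ell$ or ends with $\ell^*$, and $\|Q\ell\|^2=\mathrm{tr}Q\to0$. This proves the second claim. ∎

## 5. Trapping near a stable cycle

Call $\omega_t=(x_t,m_{t-1},\nu_{t-1})$ the *state*, and give it the sum of the three norms. The rule maps $\omega_t$ to $\omega_{t+1}$.

**Proposition 7.** *For a stable cycle there is $\kappa<1$ such that, almost surely, the following holds. Let $k=k_N\le K/3$ be even, with $k\to\infty$; it may depend on the realization. Suppose that for every fixed $j\in\mathbb Z$, at time $t=k+j$ the algorithm uses the rule, $\xi_t=o(1)$, and $\nu_t-\nu_t^*\to0$.*

*Run the rule from any state $\omega_k'=\omega_k+o(1)$. Then for large $N$ there is a $d$-periodic orbit $\omega^\infty_t$ with*
$$\omega_k^\infty=\omega_k+o(1),\qquad \omega_{k+1}^\infty=\omega_{k+1}+o(1),\qquad \sup_{t\ge k}\kappa^{k-t}\|\omega_t'-\omega_t^\infty\|\to0 .$$

*Proof.* Shift time so that $k=0$. By (4) and (L1), $\mu_t\to\mu_t^*$ for each fixed $t\in\mathbb Z$.

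**Step 1: the run is nearly periodic.** Let $G_1,G_2$ be jointly Gaussian and centred, with equal variances. For Lipschitz $\varphi$, the Hermite expansion and the inequality $1-r^n\le n(1-r)$ on $[-1,1]$ give
$$\mathbb E(\varphi(G_1)-\varphi(G_2))^2\le\mathbb E\varphi'(G_1)^2\ \mathbb E(G_1-G_2)^2 .$$
Put $\Delta_t=\limsup_N\|m_{t+d}-m_t\|^2$. By (4), (L1) and this inequality applied conditionally on $Y$, we have $\Delta_t\le\chi_t\Delta_{t-1}$. The $\Delta_t$ are bounded over $t\in\mathbb Z$, so (S2) forces $\Delta_t=0$. By (4) again,
$$\omega_{t+d}=\omega_t+o(1)\quad\text{for each fixed }t.\tag{6}$$

**Step 2: difference equations.** Let $x_t^\circ,m_t^\circ,\beta_t^\circ,\mu_t^\circ$ be the values of the run at time 0 or 1, according to the parity of $t$. Derivatives of the rule at time $t$ are evaluated at $(x_t^\circ,y;\mu_t^\circ)$. Put
$$D_t=\mathrm{diag}(f'),\qquad b_t^\circ=\mathrm{tr}D_t,\qquad \Gamma_t=\Phi\beta_{t-1}^\circ .$$
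Then $x_t^\circ=\alpha_{t-1}^*\theta+\Gamma_t+o(1)$ and $\mathrm{tr}D_t^2\to\chi_t$.

Let $E$ be spanned, over both parities, by the columns of
$$\theta,\ Z,\ \Phi,\ D_t\theta,\ D_tZ,\ D_t\Phi,\ g',\ h',\ f'',\ \partial_\mu f .$$
For each possible value of $k$, the triple $(D_0,D_1,E)$ is $\mathcal F$-measurable. We set it to zero if the parameters lie outside the regular neighbourhoods. Lemma 6 then covers all values of $k$ simultaneously.

Take any two distinct states equal to $\omega_0+o(1)$ and run the rule from both. The prefix $\delta$ denotes the difference between the runs divided by their initial distance.

By regularity and the boundedness of $\|A\|_{\rm op}$, each step is Lipschitz near the reference states, with a constant independent of $N$. So for fixed $t$, both runs stay within $o(1)$ of the reference values, and all $\delta$-quantities are bounded.

Fix a horizon $L$. For $0\le t\le L$, the mean value theorem and (L1) give, up to $o(1)$,
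$$
\begin{aligned}
\delta\mu_t&=(\delta\nu_{t-1},\langle g',\delta x_t\rangle),&
\delta\nu_t&=\langle h',\delta x_t\rangle+\langle\partial_\mu h\rangle\delta\mu_t,\\
\delta b_t&=\langle f'',\delta x_t\rangle+\langle\partial_\mu f'\rangle\delta\mu_t,&
\delta m_t&=D_t\delta x_t+(\partial_\mu f)\delta\mu_t+r_t,\\
\delta x_{t+1}&=A\,\delta m_t-b_t^\circ\delta m_{t-1}-\delta b_t\,m_{t-1}^\circ .
\end{aligned}\tag{7}
$$
Here $r_t$ is supported on a set $J$ with $|J|=o(N)$, and $|r_{t,i}|\le C|\delta x_{t,i}|$.

To justify this, average $f'$ along the segment between the two runs. The average differs from the diagonal of $D_t$ by a vector with bounded entries and norm $\epsilon_N\to0$. Put into $J$ the at most $\epsilon_NN$ coordinates where that vector exceeds $\sqrt{\epsilon_N}$ in absolute value, and take the union over $t\le L$. The vector $r_t$ need not be $o(1)$.

Set $c_t=Z^*\delta m_t$ and $n_t=P\delta m_t$ for $t\ge-1$, and define $w_t,u_t$ by (5). Substituting (3) into the last equation of (7) gives, for $t\ge0$,
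$$\delta x_{t+1}=\delta\alpha_t\theta+\Phi c_t+Ze_t+w_{t+1}+o(1),\tag{8}$$
where
$$e_t=\Phi^*\delta m_t-b_t^\circ c_{t-1}-\delta b_t\beta_{t-1}^\circ-Z^*w_{t+1}.\tag{9}$$
Since $u_t=\delta m_t-Zc_t-D_tw_t$, for $t\ge1$ we get
$$u_t=D_t(\delta\alpha_{t-1}\theta+\Phi c_{t-1}+Ze_{t-1})+(\partial_\mu f)\delta\mu_t+r_t-Zc_t+o(1).\tag{10}$$

Split the coefficient vectors orthogonally, with scalar parallel parts:
$$c_t=c_t^\parallel\beta_t^\circ+c_t^\perp,\qquad e_t=e_t^\parallel\beta_{t-1}^\circ+e_t^\perp .$$
Because $m_{t-2}^\circ=m_t^\circ$, equation (8) becomes, for $t\ge1$,
$$\delta x_t=v_t+\Phi c_{t-1}^\perp+Ze_{t-1}^\perp+w_t+o(1),\qquad v_t=\delta\alpha_{t-1}\theta+c_{t-1}^\parallel\Gamma_t+e_{t-1}^\parallel m_t^\circ .\tag{11}$$

**Step 3: all components decay.** Say that a quantity indexed by $t$ *decays* if the $\limsup_N$ of its norm is at most $C\kappa_1^t$ for $t\le L$. Here $C$ and $\kappa_1<1$ must not depend on $L$ or on the two initial states. Quantities at times $-1$ and $0$ are bounded by such constants. A stable periodic linear recursion with decaying forcing has a decaying solution.

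We repeatedly use the following consequence of (L1). If $\beta'\perp\beta_{t-1}^\circ$, then in empirical averages $\Phi\beta'$ acts as a centred Gaussian of variance $|\beta'|^2$, independent of $(y,\Gamma_t)$.

*(i) The vector $Qw_t$.* Let $Q$ project onto $E+\mathbb R^J$. By (10), $u_s=Qu_s+o(1)$ for $s\ge1$. Lemma 6 gives
$$Qw_t=QV_{t,-1}u_{-1}+QV_{t,0}u_0+o(1),$$
which decays. Hence inner products of $w_t$ with bounded vectors of $E+\mathbb R^J$ decay.

*(ii) The vector $e_t^\perp$.* Test (9) against a unit vector $\beta'\perp\beta_{t-1}^\circ$, and insert (7) and (11).

The inner products of $\Phi\beta'$ with $D_tv_t$ and with $\partial_\mu f$ are $o(1)$ by independence. Its inner product with $r_t$ is $o(1)$ by (L2). By polarization,
$$\langle\Phi\beta',D_t\Phi c_{t-1}^\perp\rangle=b_t^\circ\,\beta'\!\cdot c_{t-1}+o(1),$$
which cancels the second term of (9). The terms containing $w$ decay by (i). The remaining term is $\langle D_t\Phi\beta',Ze_{t-1}^\perp\rangle$, and $\|D_t\Phi\beta'\|^2\to\chi_t$. Thus
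$$|e_t^\perp|\le\sqrt{\chi_t}\,|e_{t-1}^\perp|+\text{decaying}.$$
By (S2), $e_t^\perp$ decays.

*(iii) The scalar $e_t^\parallel$.* Test (9) against $\beta_{t-1}^\circ$, and write $q=q_{t-1}^*$. The vector $\Phi c_{t-1}^\perp$ contributes $o(1)$ by independence, and $r_t$ contributes $o(1)$ by (L2). Using (i) and (ii),
$$
e_t^\parallel=\frac{\langle\Gamma_t,D_tv_t\rangle}q-\langle f'',v_t\rangle-b_t^\circ c_{t-1}^\parallel+\Big(\frac{\langle\Gamma_t,\partial_\mu f\rangle}q-\langle\partial_\mu f'\rangle\Big)\delta\mu_t+\text{decaying}.
$$
Apply (L1) and Gaussian integration by parts in $\Gamma_t$. The large bracket is $o(1)$, and
$$q^{-1}\langle\Gamma_t,D_tv_t\rangle=\langle f'',v_t\rangle+b_t^\circ c_{t-1}^\parallel+\chi_te_{t-1}^\parallel+o(1).$$
So $e_t^\parallel=\chi_te_{t-1}^\parallel+\text{decaying}$, and $e_t^\parallel$ decays by (S2). This cancellation uses that $b_t$ is the empirical average of $f'$.

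*(iv) The statistics.* We have $c_{t-1}^\parallel=\delta q_{t-1}/(2q)+o(1)$. Insert (11) into the first line of (7). The term $\Phi c^\perp_{t-1}$ contributes $o(1)$, and the contributions of $e_{t-1}$ and $w_t$ decay. What remains of $\delta x_t$ is
$$\delta\alpha_{t-1}\theta+\frac{\delta q_{t-1}}{2q}\Gamma_t,$$
which is the differential of $X^\nu$. Therefore
$$\delta\nu_t=D\Psi_t(\nu_{t-1}^*)\,\delta\nu_{t-1}+\text{decaying}.$$
By (S1), $\delta\nu_t$ decays. So do $\delta\mu_t$ and $v_t$.

*(v) The vectors $r_t$ and $c_t$.* By (11) and (L2),
$$\|r_t\|\le C\|1_J\delta x_t\|\le C\big(\|v_t\|+|e_{t-1}^\perp|+\|Qw_t\|\big)+o(1),$$
which decays. Hence $c_t=Z^*D_t\Phi c_{t-1}^\perp+\text{decaying}$. This gives $|c_t|\le\sqrt{\chi_t}\,|c_{t-1}|+\text{decaying}$, so $c_t$ decays.

*(vi) The rest.* Now $u_t$ decays by (10), and $w_t=\sum_{s<t}V_{t,s}u_s$ decays by Lemma 6. By (8) and (7), $\delta x_t$ and $\delta m_t$ decay. Thus $\delta\omega_t$ decays.

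**Step 4: contraction.** Choose an even $L$ with $C\kappa_1^L<1/2$, and let $\mathcal T$ be the map given by $L$ steps. For any $\varrho_N\to0$ and large $N$, the map $\mathcal T$ is $\tfrac12$-Lipschitz on the ball of radius $\varrho_N$ about $\omega_0$. Otherwise a sequence of violating pairs would contradict Step 3.

By (6), we may let $\varrho_N\to0$ so slowly that the ball contains $\omega_0'$ and $\|\mathcal T\omega_0-\omega_0\|\le\varrho_N/2$. Then $\mathcal T$ maps the ball into itself, and has a fixed point $\omega_0^\infty$ that attracts the ball.

The image of $\omega_0^\infty$ under $d$ steps is also fixed by $\mathcal T$, and it equals $\omega_0+o(1)$ by (6). Contraction on a larger ball of radius $o(1)$ shows that the two fixed points coincide. The intermediate steps are Lipschitz, so the proposition holds with $\kappa=2^{-1/L}$. ∎

### Proof of Theorem 1

Since $\Phi$ is independent of $m_0$, almost surely $\xi_1=o(1)$.

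Suppose $\xi_t=o(1)$ and $\nu_{t-1}\to\bar\nu_{t-1}$. By Lemma 5, $\mathrm{emp}(y,x_t,m_t)$ has the asserted limit and $\nu_t\to\bar\nu_t$. For every sequence of unit vectors $\beta'$, (L1) and integration by parts give
$$\langle\Phi\beta',m_t\rangle-b_t\,\beta'\!\cdot\beta_{t-1}\to0 .$$
So $\xi_{t+1}=o(1)$ by (4). By induction these statements hold for every fixed $t$.

They therefore hold uniformly for $t\le2k_N$ if $k_N\to\infty$ slowly enough, and Proposition 7 applies. For $t\ge k_N$, both laws in (a) are uniformly within $o(1)$ of the corresponding law on the cycle. This proves (a).

The norms $\|m_t\|$ are uniformly bounded, so the proposition also gives
$$\sup_t\kappa^{-t}\|m_t-m_t^\infty\|=O(\kappa^{-k_N}).$$
The left side does not depend on $k_N$, which may diverge arbitrarily slowly along any subsequence. Hence the left side is bounded, which proves (b). ∎

### Proof of Corollary 3

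**Stability.** Let $R(s)=\mathbb E\tanh^2(s+\sqrt s\,G)$, which is one minus the mmse of a uniform sign. It is increasing, and $R(s)\ge s/(1+s)$ by comparison with linear estimation. For $M=\tanh(s+\sqrt s\,G)$, Gaussian symmetry gives $\mathbb EM^{2j-1}=\mathbb EM^{2j}$.

Hence state evolution preserves the line $\alpha=\lambda q$ and acts there by $q\mapsto R(\lambda^2q)$. From $q_0=1-\lambda^{-2}$ it increases to $q^*$. The lower bound on $R$ also gives $\lambda^2(1-q^*)\le1$.

At $s=\lambda^2q^*$, put $u=\mathbb E(1-M^2)=1-q^*$ and $w=\mathbb EM^2(1-M^2)$, so that $0<w<u$. In the coordinates $(\alpha/\lambda,q)$,
$$D\Psi=\lambda^2\begin{pmatrix}u&-w\\2w&u-3w\end{pmatrix}.$$
The eigenvalues are $\lambda^2(u-w)=\chi$ and $\lambda^2(u-2w)$. Both have modulus less than $\lambda^2u\le1$, so (S1) and (S2) hold.

**The start.** By [15], almost surely the top eigenvalue of $A$ tends to $\lambda+\lambda^{-1}$, the others lie in $[-2-o(1),2+o(1)]$, and $\langle\theta,v\rangle^2\to1-\lambda^{-2}$. So $\lfloor K/2\rfloor$ power iterations from a Gaussian vector give a unit vector $v'=\pm v+o(1)$. By symmetry we take the sign to be $+$ and $\langle\theta,v'\rangle>0$.

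Apply Lemma 4 to these power iterations followed by AMP started from $v'$. Write $v'=Z\beta$, $\alpha=\lambda\langle\theta,v'\rangle$ and $z=\alpha\theta+\Phi\beta$. Then $\alpha^2\to\lambda^2-1$ and $\|z\|\to\lambda$. By (3),
$$\lambda+\lambda^{-1}+o(1)=\langle v',Av'\rangle=2\langle z,v'\rangle-\alpha^2/\lambda+o(1).$$
Thus $\langle z,v'\rangle\to\lambda$, and $z=\lambda v'+o(1)$.

The run from $v'$ therefore satisfies $x_1=\alpha_0\theta+\Phi\beta_0+o(1)$, and the proof of Theorem 1 applies to it. If $k_N$ grows slowly enough, the run from $v$ is within $o(1)$ of it at time $k_N$. Proposition 7 with $d=1$ finishes the proof. ∎

## 6. Proof of Theorem 2

### 6.1 Scalar facts

We drop the block index when possible. The first three $v$-derivatives of $F$ are cumulants of the tilted prior, so they are bounded by assumption. In particular the priors are sub-Gaussian. Also $F(0,0)=0$, $\partial_vF(0,0)=1$, and $\partial_BF=-\frac12\partial_v^2F-F\partial_vF$.

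Put $\check\eta(x;a)=\eta(x;a)-x$. For $|a|\le3\lambda$ these facts give
$$|\eta'|\le C,\qquad |\eta''|\le C|a|,\qquad |\check\eta'|\le C|a|(1+|x|),\qquad |\check\eta|\le C|a|(1+x^2).\tag{12}$$
Moreover $\eta$ and $\eta'$ are *polynomially Lipschitz* in $(x,a)$, meaning that their local Lipschitz constants grow at most polynomially. This follows from
$$\eta(x;a)=\frac{F(0,a^2)}a+\int_0^x\partial_vF(ax',a^2)\,dx'$$
and the smoothness of $F(0,\cdot)$.

For $X=aU+G$ we have
$$\mathbb E\,U\eta(X;a)=\frac{R(a^2)}a,\qquad \mathbb E\,\eta(X;a)^2=\frac{R(a^2)}{a^2}\ge\frac1{1+a^2},\qquad \mathbb E\,\eta'(X;a)^2=R'(a^2).\tag{13}$$
The last identity is the formula $-\mathrm{mmse}'=\mathbb E\operatorname{Var}(U\mid X)^2$ of [14]. So $R'$ is positive and continuous, and by (12),
$$H_j'(s)=\lambda^2p_j\big(1+O(\sqrt s)\big).\tag{14}$$

Since $H(s)>s$ on $(0,s^*)$, the hypothesis of the theorem means $0<H'(s^*)<1$. For $s>0$, the equation $H(s)=s$ defines a $C^1$ function $\lambda(s)$, because $H(s)$ increases from $0$ to $\infty$ in $\lambda$ with positive derivative. At a fixed point, $H'(s)=1$ exactly when $\lambda'(s)=0$. By Sard's theorem the exceptional $\lambda$ form a null set.

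If the prior is symmetric, $\eta(x;a)$ is even in $a$. Suppose it is asymmetric. The function $\Sigma$ is Lipschitz in $(x,r)$, and Plancherel's identity gives
$$\bar\Sigma(a):=\mathbb E\,\Sigma(aU+G;|a|)=\mathrm{sgn}(a)\sqrt{2/\pi}\int\big(\mathbb E\sin(avU)\big)^2e^{-v^2}dv .$$
The function $v\mapsto\mathbb E\sin(vU)$ is analytic and not identically zero. So for some $c>0$ and some integer $l$,
$$\mathrm{sgn}(a)\,\bar\Sigma(a)\ge c|a|^l\qquad(|a|\le3\lambda).\tag{15}$$

### 6.2 Quantitative estimates

Write $X\prec X'$, or $X=O_\prec(X')$, if the norm of $X$ is at most $(\log N)^CX'$ for large $N$, with $C$ independent of $t$. Almost surely, for large $N$, all $|\theta_i|$ and $|\Phi_{ij}|$ are at most $\log N$, and
$$\|S\|_{\rm op}+|\Phi^*m_0|+\big|\|m_0\|^2-p_0\big|\prec N^{-1/2}.$$

**Lemma 8.** *Let $\psi(u,g,g';a,\hat a)$ be polynomially Lipschitz on $\mathbb R^3\times[-3\lambda,3\lambda]^2$. Almost surely, uniformly over $a,\hat a$ and unit vectors $\beta,\beta'\in\mathbb R^K$,*
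$$\langle1_j\psi(\theta,\Phi\beta,\Phi\beta';a,\hat a)\rangle-p_j\,\mathbb E\psi(U_j,G,G';a,\hat a)\prec N^{-1/2},$$
*where $G,G'$ are standard Gaussian with correlation $\beta\cdot\beta'$. If $|\psi|\le C|\hat a|(1+|u|+|g|+|g'|)^C$, the bound improves to $|\hat a|N^{-1/2}+N^{-1}$.*

*Proof.* Replace the $i$-th summand by zero if its row of $(\theta,\Phi)$ has an entry larger than $\log N$ in absolute value. This changes its mean by $O(N^{-2})$. The summands are now independent and $\prec1$, or $\prec|\hat a|$ in the second case.

Apply Hoeffding's inequality with failure probability $e^{-\log^4N}$ at each point of an $N^{-2}$-net of the parameters. The net has $e^{O(\log^3N)}$ points. The Lipschitz bound extends the estimate from the net. ∎

Let $\tilde m_t,\tilde\beta_t,\tilde\xi_{t+1}$ be $m_t,\beta_t,\xi_{t+1}$ divided by $\|m_t\|$, and put $a_{t+1}=\lambda\langle\theta,\tilde m_t\rangle$. Then $|a_t|\le2\lambda$, and (4) reads
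$$\tilde x_t=\bar x_t+\tilde\xi_t,\qquad \bar x_t=a_t\theta+\Phi\tilde\beta_{t-1}.$$

Fix $\delta=N^{-1/2}(\log N)^C$ with $C$ large. As long as $\|\tilde\xi_t\|\le N^{-2/5}$, Lemma 8 gives
$$|\hat r_t^2-a_t^2|\le C(\delta+\|\tilde\xi_t\|).\tag{16}$$
It also gives $\|1_t\Phi\|_{\rm op}\le\sqrt{p_t}+\delta$ and, with integration by parts,
$$\big|\Phi^*\big(1_t\eta(\bar x_t;\hat a_t)\big)-\langle1_t\eta'(\bar x_t;\hat a_t)\rangle\tilde\beta_{t-1}\big|\le\delta .$$
Combining these with (4) and (12),
$$\|\tilde\xi_{t+1}\|\le\frac{(\sqrt{p_t}+\delta)\,\|\eta(\tilde x_t;\hat a_t)-\eta(\bar x_t;\hat a_t)\|+C|\hat a_t|\,\|\tilde\xi_t\|+\delta}{\|m_t\|}+\delta .\tag{17}$$

### 6.3 The linear phase

Fix $\varepsilon\in(0,1/20]$, to be chosen in Section 6.4. Let $\tau$ be the first time with $|a_t|>N^{-\varepsilon}$, or $\lfloor K/4\rfloor$ if that is earlier.

**The residual stays small.** We have $\|\tilde\xi_1\|\le\delta$. Suppose $t<\tau$ and $\|\tilde\xi_t\|\le K^2\delta$. Then all entries of $\bar x_t$ and $\tilde x_t$ are $\prec1$, and $|\hat a_t|\le2N^{-\varepsilon}$ by (16).

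By (12), $\eta'=1+O_\prec(N^{-\varepsilon})$ between the corresponding entries, and
$$\|m_t\|=\sqrt{p_t}+O_\prec(N^{-\varepsilon}),\qquad \tilde m_t=p_t^{-1/2}1_t\Phi\tilde\beta_{t-1}+O_\prec(N^{-\varepsilon}).\tag{18}$$
So (17) gives $\|\tilde\xi_{t+1}\|\le(1+O_\prec(N^{-\varepsilon}))\|\tilde\xi_t\|+C\delta$. By induction, $\|\tilde\xi_t\|\le C'K\delta\le K^2\delta$ for all $t\le\tau$.

**The iterates are nearly orthonormal.** Let $s<t<\tau$. If the blocks differ, then $\langle\tilde m_s,\tilde m_t\rangle=0$. Otherwise, for $s\ge1$, (18) and Lemma 8 give
$$\langle\tilde m_s,\tilde m_t\rangle=\langle\tilde m_{s-1},\tilde m_{t-1}\rangle+O_\prec(N^{-\varepsilon}).$$
For $s=0$ the inner product is $\prec N^{-\varepsilon}$, because $|\Phi^*m_0|\prec N^{-1/2}$.

Since $K\prec1$, the Gram matrix is $I+O_\prec(N^{-\varepsilon})$. Hence, for $t<\tau$, we have $z_t=\tilde m_t+O_\prec(N^{-\varepsilon})$, and $\tilde\beta_t$ is within $O_\prec(N^{-\varepsilon})$ of the $t$-th coordinate vector.

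**The signal obeys a noisy linear recursion.** Define
$$\gamma_0=\frac{\sqrt N\langle\theta,m_0\rangle}{\|1_0\theta\|},\qquad \gamma_t=\frac{\sqrt N\langle1_t\theta,\phi_{t-1}\rangle}{\|1_t\theta\|}\quad(1\le t<K).$$
On the exponentially unlikely event that a denominator vanishes, use fresh Gaussians. The $\gamma_t$ are i.i.d. standard Gaussian, so eventually all $|\gamma_t|\le\log N$. Also $a_1=\lambda\gamma_0N^{-1/2}+O_\prec(N^{-1})$.

For $1\le t<\tau$, expand
$$\langle\theta,m_t\rangle=a_t\|1_t\theta\|^2+\langle1_t\theta,\Phi\tilde\beta_{t-1}\rangle+\langle1_t\theta,\tilde\xi_t\rangle+\langle1_t\theta,\check\eta(\tilde x_t;\hat a_t)\rangle .$$
We estimate the four terms.

1. The first is $a_t(p_t+O_\prec(N^{-1/2}))$.
2. The second is $\sqrt{p_t/N}\,\gamma_t+O_\prec(N^{-1/2-\varepsilon})$, because $|\Phi^*(1_t\theta)|\prec N^{-1/2}$.
3. By Lemma 4, $\tilde\xi_t\in\mathrm{span}(z_0,\dots,z_{t-1})$. For $s<t$, the number $\langle1_t\theta,\tilde m_s\rangle$ is $0$ or $a_{s+1}/\lambda$, so $\langle1_t\theta,z_s\rangle\prec N^{-\varepsilon}$. The third term is therefore $\prec N^{-1/2-\varepsilon}$.
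4. By (12) and the improved bound in Lemma 8, the fourth is $p_t\mathbb E[U\check\eta(a_tU+G;\hat a_t)]+O_\prec(N^{-1/2-\varepsilon})$, with the expectation over $U,G$ only. Since $\mathbb EU=0$, we may subtract $\check\eta(G;\hat a_t)$ inside. The expectation is then $O(|a_t||\hat a_t|)$ by (12).

Multiplying by $\lambda/\|m_t\|$,
$$a_{t+1}=\lambda\sqrt{p_t}\,a_t+\frac{\lambda\gamma_t}{\sqrt N}+O_\prec\big(N^{-\varepsilon}(|a_t|+N^{-1/2})\big).\tag{19}$$

Let $\Pi_1=1$ and $\Pi_{t+1}=\lambda\sqrt{p_t}\,\Pi_t$, so that $\Pi_t\asymp\Lambda^{t/4}$. Divide (19) by $\Pi_{t+1}$ and apply the discrete Gronwall inequality. For $t\le\tau$,
$$\frac{\sqrt N\,a_t}{\Pi_t}=\lambda\sum_{s<t}\frac{\gamma_s}{\Pi_{s+1}}+O_\prec(N^{-\varepsilon}).\tag{20}$$

Define $\zeta=\lambda\sum_{s<K}\gamma_s/\Pi_{s+1}$. It is centred Gaussian, and its variance tends to
$$\lambda^2\,\frac{1+(\lambda^2p_1)^{-1}}{1-\Lambda^{-1}},$$
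which is the stated value. From now on we consider only those $N$ with $|\zeta|\ge1/\log N$. This event has probability tending to one.

By (20) and the definition of $\tau$, we have $\Pi_\tau^{-1}\prec N^{-1/2+\varepsilon}$. So the tail of the series for $\zeta$ is negligible, and
$$a_\tau=\Pi_\tau\zeta N^{-1/2}(1+o(1)).$$
By (19), $|a_\tau|\le CN^{-\varepsilon}$. Thus $\tau=O(\log N)$, and so $|a_\tau|>N^{-\varepsilon}$.

By (14) and induction, $s_t=(1+o(1))\Pi_t^2\zeta^2/N$ for $t\le\tau$. We conclude that
$$a_\tau^2/s_\tau\to1,\qquad \mathrm{sgn}\,a_\tau=\mathrm{sgn}\,\zeta,\qquad \max_{t\le\tau}(a_t^2+s_t)\to0 .\tag{21}$$

### 6.4 The nonlinear phase

Take $\varepsilon$ small enough that $2\varepsilon l<1/5$ for each asymmetric prior. Suppose that at some time $t$,
$$\|\tilde\xi_t\|\le N^{-2/5},\qquad |a_t|\ge N^{-2\varepsilon}.\tag{22}$$
By (16), $\hat r_t=|a_t|+O(N^{-1/5})$.

For an asymmetric prior, the sign statistic in (2) equals $p_t\bar\Sigma(a_t)+O(N^{-1/5})$. It has the sign of $a_t$ by (15). For a symmetric prior the sign is irrelevant. In both cases,
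$$m_t=1_t\eta(\bar x_t;a_t)+O(N^{-1/5}).$$
Lemma 8 and (13) now give
$$\alpha_t=\frac{\lambda p_tR_t(a_t^2)}{a_t}+O(N^{-1/5}),\qquad q_t=\frac{p_tR_t(a_t^2)}{a_t^2}+O(N^{-1/5}).\tag{23}$$
In particular $q_t$ is bounded below. Together with (17), this yields
$$\mathrm{sgn}\,a_{t+1}=\mathrm{sgn}\,a_t,\qquad a_{t+1}^2=H_t(a_t^2)\big(1+O(N^{-1/10})\big),\qquad \|\tilde\xi_{t+1}\|\le C_1(\|\tilde\xi_t\|+\delta),\tag{24}$$
where $C_1>1$ does not depend on $\varepsilon$.

Put $c_0=1/(20\log C_1)$ and $t_1=\tau+\lfloor c_0\log N\rfloor$. Iterating the last bound gives $\|\tilde\xi_t\|\prec N^{-9/20}$ for $t\le t_1$, as long as (22) has held at the earlier times from $\tau$ on. So the first condition in (22) cannot be the first to fail.

Choose $s_\flat\in(0,s^*)$ with $H(s)\ge\Lambda^{1/2}s$ on $(0,s_\flat]$. Let $T$ be the first odd time with $s_T\ge s_\flat$. Geometric growth gives
$$\sum_{t\le T}\sqrt{s_t}\le C,\qquad \tau<T\le\tau+C_2\varepsilon\log N,\qquad s_t\ge cs_\tau\ \ (t\ge\tau),\tag{25}$$
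where $C_2$ does not depend on $\varepsilon$. We now fix $\varepsilon$ so that also $C_2\varepsilon\le c_0/2$.

By (14), $d\log H_j/d\log s=1+O(\sqrt s)$. Put $\mathcal L_t=|\log(a_t^2/s_t)|$. For $\tau\le t<t_1$ and while $\mathcal L_t\le1$, the second condition in (22) holds by (25), and (24) gives
$$\mathcal L_{t+1}\le(1+C\sqrt{s_t})\,\mathcal L_t+O(N^{-1/10}).$$
By (21) and (25), $\max_{\tau\le t\le T}\mathcal L_t\to0$.

We have $s_T\in[s_\flat,s^*)$. The iterates of $H$ converge to $s^*$ uniformly on $[s_\flat,s^*]$, and $H$ is a strict contraction near $s^*$. After time $T$, a bounded number of steps therefore brings both sequences into the contracting neighbourhood. There, errors of size $o(1)$ per step remain $o(1)$.

Thus (22) holds on all of $[\tau,t_1]$, and
$$\max_{1\le t\le t_1}\Big(\big|a_t-\mathrm{sgn}(\zeta)\sqrt{s_t}\big|+\|\tilde\xi_t\|\Big)\to0 .\tag{26}$$

### 6.5 All later times

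Pass to a subsequence on which $\varsigma=\mathrm{sgn}\,\zeta$ is constant. Consider the rule of type (1) with $\nu=(\alpha,q)$, $g_t=1_tx^2$, and
$$f_t\big(x,y;(\alpha,q,w)\big)=1_t\,\eta_t\Big(\frac x{\sqrt q};\ \varsigma\sqrt{\frac w{p_tq}-1}\Big).$$
This is (2) with the sign frozen. We include both values of $\varsigma$ in the family of Lemma 6.

Let $\nu_t^*$ be given by the main terms of (23) at $a_t=\varsigma\sqrt{s_t^*}$. This is a $d$-periodic orbit of state evolution. When $d=1$, this uses that a fixed point of $H_1\circ H_1$ is fixed by the increasing map $H_1$. The rule is regular near the orbit by Section 6.1.

**Condition (S1).** Near the cycle, $\Psi_t$ depends on $(\alpha,q)$ only through $s=\alpha^2/q$, and it maps $s$ to $H_t(s)$. So $D\Psi_2D\Psi_1$ has rank one, and its nonzero eigenvalue is $H'(s^*)<1$.

**Condition (S2).** We have $q_{t-1}^*=s_t^*/(\lambda^2s_{t-1}^*)$. By (13),
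$$\chi_t=\frac{p_tR_t'(s_t^*)}{q_{t-1}^*}=H_t'(s_t^*)\frac{s_{t-1}^*}{s_t^*},\qquad\text{so}\qquad\chi_1\chi_2=H'(s^*)<1 .$$

Take an even $k=\tau+\frac34c_0\log N+O(1)$. Both $k-T$ and $t_1-k$ tend to infinity. By (23) and (26), the hypotheses of Proposition 7 hold. So the frozen iteration started at $\omega_k$ converges geometrically, and it stays uniformly within $o(1)$ of $\omega_k$ or $\omega_{k+1}$, according to parity.

On a block with an asymmetric prior, its sign statistic is then $p_t\bar\Sigma_t(\varsigma\sqrt{s_t^*})+o(1)$, uniformly in $t\ge k$. This has sign $\varsigma$. By induction, algorithm (2) coincides with the frozen iteration for all $t\ge k$.

Now $\rho(t,N)=a_{t+1}^2/(\lambda^2\|1_t\theta\|^2)$ and $s_{t+1}=\lambda^2p_tR_t(s_t)$. For $t\le k+1$, part (a) follows from (26) and Lemma 5. For later times it follows from the trapping just proved, since $\sup_{t\ge k}|s_t-s_t^*|\to0$. The trapping also gives (b).

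Finally, (14) and (25) give $s_t\asymp\Lambda^{t/2}\zeta^2/N$ for $t\le T$. Hence
$$T=\frac{2\log(N/\zeta^2)}{\log\Lambda}+O(1).$$
Along odd times, $s_t$ is increasing and crosses any fixed level in $(0,s^*)$ within $O(1)$ steps of $T$. Together with (a) and the tightness of $\log\zeta^2$, this proves (c). ∎
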